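\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\title{Below the Effective Dimension: Tight Communication\\ Lower Bounds for the Distributed Newton Step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sketched and distributed Newton methods converge at a rate independent of the condition number $\kappa$ once the local sketches are larger than the effective dimension of the Hessian. We prove that with smaller sketches, accelerated first-order methods are optimal among \emph{all} randomized protocols with limited communication. Computing a Newton step in dimension $d$ to accuracy $\eps$ with $B$ bits takes $\Omega(\sqrt\kappa\log\min\{1/\eps,\,d^2/(B\sqrt\kappa)\})$ rounds, for $\kappa\lesssim d$. With any number of rounds it takes $\Omega(d\sqrt\kappa/\log\kappa)$ bits, for $\kappa\le d^{2/3}$. Both bounds hold for two workers with i.i.d.\ Gaussian data and unlimited computing power. Earlier bounds of this order restricted either the form of the algorithm or its access to the data. On the hard distribution we also find the exact optimal rate per round, which tends to the Marchenko--Pastur rate of conjugate gradients as the number of workers grows. Lower bounds for adaptive Hessian sketching and for multi-pass streaming follow. The main tool is an information-theoretic form of the Busemann--Straus--Grinberg inequality on sections of star bodies.
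\end{abstract}

\section{Introduction}

An iteration of Newton's method for an L2-regularized convex objective on $\RR^d$ requires the vector
\begin{equation}\label{eq:step}
u=(H+\lambda I)^{-1}g,
\end{equation}
where $H\succeq0$ is the Hessian, $g$ is the gradient and $\lambda>0$. When the computation is spread over $q$ workers, communication is often the main cost. If $\|H\|\le\kappa\lambda$, Chebyshev iteration finds $u$ to accuracy $\eps$ in $O(\sqrt\kappa\log(1/\eps))$ rounds. In each round a worker sends one vector, rounded to $O(\log(d\kappa/\eps))$ bits per entry. Distributed second-order methods aim to remove the factor $\sqrt\kappa$ without sending $d\times d$ matrices.

Romanov, Zhang and Pilanci \cite{RZP} do so by averaging debiased inverses of Gaussian sketches. They need the sketch size $m$ to exceed the effective dimension $\mathsf d_H(\lambda)=\tr(H(H+\lambda I)^{-1})$, since otherwise the Marchenko--Pastur equation for their correction has no root. Related methods have similar requirements. This leaves a basic question. \emph{When the local sketches are smaller than the effective dimension, can any use of local computation and short messages beat first-order methods?} We show that in general it cannot.

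\paragraph{The model:} Worker $i$ holds a matrix $X_i\in\RR^{m\times d}$, which is its sketch or its share of the data, and
\[
H=\frac1N\sum_{i=1}^qX_i^\top X_i,\qquad N=qm.
\]
The pair $(\lambda,g)$ is public, and both public and private coins are allowed. In each of $T$ rounds, the workers simultaneously post words on a public board. Each word belongs to a prefix-free code determined by the public history, and is an arbitrary measurable function of what its author knows. The total length of all words is always at most $B$ bits. The server's output is a function of the public information. Computation, and messages from the server, are therefore free.

\begin{definition}
A protocol is a \emph{$(\kappa,\eps)$-solver} if, on every input with $\|H\|\le\kappa\lambda$, its output satisfies $\|\hat u-u\|_{H+\lambda I}\le\eps\|u\|_{H+\lambda I}$ with probability at least $2/3$.
\end{definition}

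Here $\|x\|_A^2=x^\top Ax$. An $\eps$-accurate inverse Hessian in the sense of \cite{RZP} gives this accuracy. It amounts to reducing the optimality gap of a strongly convex quadratic by the factor $\eps^2$, so our lower bounds apply to distributed smooth strongly convex optimization in general.

\paragraph{Outline and Contributions:}
\begin{itemize}
\item Section~\ref{sec:geometry} introduces Gaussian sketches with a hidden null vector. A classical inequality of integral geometry limits how much a worker can add to public knowledge of this vector.
\item Section~\ref{sec:rate} shows that in any protocol this knowledge grows by at most the factor $(N-m)/(d-1-m)$ per round, up to an additive term. An explicit procedure attains this factor.
\item Section~\ref{sec:newton} contains the main results, Theorems~\ref{thm:rounds} and~\ref{thm:bits}. In the ranges stated there, every solver obeys
\[
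T\gtrsim\sqrt\kappa\,\log\min\Big\{\frac1\eps,\frac{d^2}{B\sqrt\kappa}\Big\}
\qquad\text{and}\qquad
B\gtrsim\frac{d\sqrt\kappa}{\log\kappa}.
\]
For example, take $\kappa=d^{0.1}$ and $\eps=1/d$. Then raising the budget from about $d^{1.05}$ bits to $d^{1.9}$ bits saves at most a constant factor in rounds. We deduce bounds for streaming, and for the access model of \cite{RZP}, in which fresh sketches $SHS^\top$ are drawn in each round.
\end{itemize}

\subsection{Related Works}

DANE \cite{DANE}, GIANT \cite{GIANT} and determinantal averaging \cite{DM} obtain fast rates from large local samples. The inversion bias of such methods is studied further in \cite{RZP,Niu,LS}.

The closest lower bound is due to Arjevani and Shamir \cite{AS}. They prove $\Omega(\sqrt\kappa\log(1/\eps))$ rounds for methods whose iterates obey a linear span condition, using a specially designed partition of the data. Without the span condition they treat a single round. The study of total communication began with Tsitsiklis and Luo \cite{TL}. Their lower bound and its randomized extension \cite{KA} are, per worker, linear in $d$ up to logarithms and have no polynomial dependence on $\kappa$. Bounds of order $d^2$ are known for linear systems without control on the conditioning \cite{VWW}. Dagan, Kur and Shamir \cite{DKS} prove a quadratic space bound for finding an approximate null vector in one pass, and our hard problem is of the same kind. We know of no published bound polynomial in $\kappa$ for unrestricted randomized protocols.

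Much more is known for matrix--vector queries \cite{SAR,BHSW} and for general first-order methods \cite{CMW}. From Simchowitz, El Alaoui and Recht \cite{SAR} we take the plan of planting a vector just beyond a spectral edge and bounding the growth of information about it. Radon transforms on the sphere entered communication complexity in \cite{KR} and were applied to distributed optimization in \cite{Gh}. Our argument depends on the sharp exponents in Theorem~\ref{thm:BSG} below.

\section{Gaussian Sketches and Integral Geometry}\label{sec:geometry}

Logarithms are natural, $\MI$ denotes mutual information, and $c,C>0$ are absolute constants that may change between statements. Let $\sigma$ be the uniform law on the unit sphere of $\RR^d$, and $\sigma_E$ that on the unit sphere of a subspace $E$. We assume $d\ge4$ and $1\le m\le d-2$, and write $n=d-1$ and $k=d-m$.

\paragraph{The planted model:} Draw $v\sim\sigma$. Given $v$, all rows of $X_1,\dots,X_q$ are i.i.d.\ $\mathcal N(0,I-vv^\top)$. Independently of the rows, the gradient is
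\[
g=\sqrt{s_0}\,v+\xi,\qquad \xi\sim\mathcal N(0,I).
\]
Comparing the law of $g$ given $v$ with $\mathcal N(0,I)$ shows that $\MI(v;g)\le s_0/2$.

Let $Y_i$ consist of $X_i$ and the private coins of worker $i$. By rotation invariance, $\ker X_i$ is a uniformly random $k$-dimensional subspace. Given $Y_i$, the vector $v$ is uniform on the unit sphere of this subspace.

\paragraph{Sections of star bodies:} The following inequality is due to Busemann and Straus \cite{BS} and to Grinberg \cite{Gr}. For the version with Borel sets, see Gardner \cite{Ga}.

\begin{theorem}\label{thm:BSG}
Let $K\subset\RR^d$ be a bounded Borel set, $E$ a uniformly random $k$-dimensional subspace, and $\omega_j$ the volume of the unit ball in $\RR^j$. Then
\[
\Ex\big[(\mathrm{vol}_k(K\cap E)/\omega_k)^d\big]\le(\mathrm{vol}_d(K)/\omega_d)^k.
\]
\end{theorem}

For a function $f\ge0$ on the sphere, put $Rf(E)=\int f\,d\sigma_E$. Apply the theorem to the star-shaped set with radial function $f^{1/k}$, using monotone convergence if $f$ is unbounded. This gives
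\begin{equation}\label{eq:radon}
\Ex\big[Rf(E)^d\big]\le\Big(\int f^{d/k}\,d\sigma\Big)^k.
\end{equation}

\begin{lemma}\label{lem:key}
Let $Y=Y_i$, and let $U$ be any random variable with $\MI(v,Y;U)<\infty$. Then
\begin{equation}\label{eq:key}
(n-m)\,\MI(v;U)\le n\,\MI(v;U\mid Y)+\MI(Y;U\mid v).
\end{equation}
\end{lemma}
\begin{proof}
Let $p_U$ be the density of $v$ given $U$, with respect to $\sigma$. Put $f_U=p_U^{k/d}$ and $\rho=Rf_U(\ker X_i)$. If $Y$ and $U$ were independent, $\rho^d$ would have mean at most $1$, by \eqref{eq:radon}. If $v$ and $U$ were independent given $Y$, then $f_U(v)/\rho$ would have mean at most $1$. The variational inequality (Lemma~\ref{lem:DV}) therefore gives, under the true law,
\[
\Ex\log\rho^d\le\MI(Y;U),\qquad \Ex\log(f_U(v)/\rho)\le\MI(v;U\mid Y).
\]
Hence $k\,\MI(v;U)=d\,\Ex\log f_U(v)\le d\,\MI(v;U\mid Y)+\MI(Y;U)$. Now substitute the chain rule identity $\MI(Y;U)=\MI(v;U)+\MI(Y;U\mid v)-\MI(v;U\mid Y)$.
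\end{proof}

Think of $U$ as the board. Then $\MI(v;U\mid Y)$ is what the worker has learned from others. The lemma says that the worker can amplify this by at most $n/(n-m)$, and that each further nat about $v$ costs $n-m$ nats of communication.

\section{The Optimal Rate of an Arbitrary Protocol}\label{sec:rate}

Let $\Pi_t$ be the public information after $t$ rounds, including $g$ and the public coins. Put $J_t=\MI(v;\Pi_t)$ and
\[
\beta=\frac m{n-m},\qquad \varrho=(q-1)\beta=\frac{N-m}{n-m},\qquad \Gamma_T=1+q\beta\sum_{t=0}^{T-1}\varrho^t.
\]

\begin{theorem}\label{thm:growth}
In the planted model, every protocol with $T$ rounds and $B$ bits satisfies
\[
J_T\le\Gamma_T\,(s_0/2+B/n).
\]
\end{theorem}
\begin{proof}
Read the posts in sequence, ordering those of one round by author. Given $v$ and $\Pi_0$, the $Y_i$ are independent, and the inputs that produce a given list of posts form a product set. So the $Y_i$ remain independent given $v$ and any history $h$.

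Suppose worker $j$ posts $M$ after the history $h$. Then $\MI(v;M\mid h,Y_j)=0$. For $i\ne j$, the variables $M$ and $Y_i$ are independent given $(v,h)$, so $\MI(v;M\mid h,Y_i)\le\MI(v;M\mid h)$. Likewise $\MI(v;\Pi_0\mid Y_i)\le J_0$. Summing with the chain rule gives, for every history $\Pi$,
\begin{equation}\label{eq:conserve}
\sum_{i=1}^q\MI(v;\Pi\mid Y_i)\le(q-1)\,\MI(v;\Pi)+J_0.
\end{equation}
Independence given $v$ also gives
\begin{equation}\label{eq:budget}
\sum_{i=1}^q\MI(Y_i;\Pi\mid v)\le\MI(Y_1,\dots,Y_q;\Pi\mid v)\le B.
\end{equation}

Let $M_i$ be the post of worker $i$ in round $t$, and let $a_i=\MI(v;M_i\mid\Pi_{t-1})$. These posts are independent given $(v,\Pi_{t-1})$, so $J_t-J_{t-1}\le\sum_ia_i$. Apply Lemma~\ref{lem:key} with $U=(\Pi_{t-1},M_i)$. Since $M_i$ is a function of $(Y_i,\Pi_{t-1})$,
\[
(n-m)(J_{t-1}+a_i)\le n\,\MI(v;\Pi_{t-1}\mid Y_i)+\MI(Y_i;\Pi_t\mid v).
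\]
Sum over $i$ and use \eqref{eq:conserve} and \eqref{eq:budget}:
\[
(n-m)\big((q-1)J_{t-1}+J_t\big)\le n(q-1)J_{t-1}+nJ_0+B.
\]
This is $J_t\le\varrho J_{t-1}+(1+\beta)(J_0+B/n)$. The claim follows by induction, because $\Gamma_0=1$ and $\Gamma_t=\varrho\Gamma_{t-1}+1+\beta$.
\end{proof}

To pass from information to estimation, let $\hat v$ be a unit vector computed from an observation $U$. Apply Lemma~\ref{lem:DV} to $\dist(v,\RR\hat v)^{-(d-3)}$, and then use Lemma~\ref{lem:moment} and Jensen's inequality. We obtain
\begin{equation}\label{eq:overlap}
-\log\big(1-\Ex\ip{\hat v}{v}^2\big)\le\frac{2\,\MI(v;U)+\log(ed)}{d-3}.
\end{equation}

\subsection{A Matching Procedure}

Algorithm~\ref{alg:main} shows that $\Gamma_T$ cannot be improved. It is a linear message passing scheme in the spirit of orthogonal AMP \cite{MP}. Let $P_i$ be the orthogonal projection onto $\ker X_i$, and let $A_i=(1+\beta)P_i-I$.

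\begin{algorithm}[ht]
\caption{Non-backtracking local projections}\label{alg:main}
\begin{algorithmic}[1]
\State Set $z_{i,0}=0$ for all $i$.
\For{$t=1,\dots,T$}
\State Each worker $i$ posts $z_{i,t}=A_i\big(g+\sum_{j\ne i}z_{j,t-1}\big)$, rounded to multiples of $\|g\|/d^2$.
\EndFor
\State \Return the unit vector $\hat v$ in the direction of $g+\sum_iz_{i,T}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:exact}
Fix $q\ge2$, $T$ and $\eta>0$. Let $d\to\infty$ with $s_0=\eta d$ and $m/d\to\alpha\in(0,1)$, and let $\beta,\varrho,\Gamma_T$ denote their limits. Every $T$-round protocol with $B=o(d^2)$ has
\[
\limsup\Ex\ip{\hat v}v^2\le1-e^{-\eta\Gamma_T}.
\]
Algorithm~\ref{alg:main} uses $O(d\log d)$ bits and has $\lim\Ex\ip{\hat v}v^2=\eta\Gamma_T/(1+\eta\Gamma_T)$.
\end{theorem}
\begin{proof}
The first claim follows from Theorem~\ref{thm:growth} and \eqref{eq:overlap}.

For the second, the $A_i$ have bounded norm. So $O(\log d)$ bits per entry suffice, and rounding changes the unnormalized output by $o(\|g\|)$. Without rounding that output is $\Phi g$, where $\Phi=\sum_wA_w$. The sum is over words $w=(i_1,\dots,i_\ell)$ with $0\le\ell\le T$ and distinct adjacent letters, and $A_w=A_{i_1}\cdots A_{i_\ell}$. Since $A_iv=\beta v$, we have $\Phi v=\sum_w\beta^{|w|}v=\Gamma_Tv$.

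On $v^\perp$, the $A_i$ are independent and rotation invariant given $v$, with $\tr A_i=0$ and $\frac1n\tr A_i^2=\beta$. They are therefore asymptotically free \cite{CS}, so $\frac1n\tr(A_w^\top A_{w'})\to\beta^{|w|}\mathbf 1\{w=w'\}$ in probability. It follows that $\|P_{v^\perp}\Phi g\|^2/d\to\Gamma_T$, while $\ip{\Phi g}v^2/d\to\eta\Gamma_T^2$.
\end{proof}

\begin{remark}
The two expressions in Theorem~\ref{thm:exact} agree to first order as $\eta\to0$. If $\varrho>1$, the least number of rounds needed for squared overlap $1/2$ is $\log(1/\eta)/\log\varrho+O_{q,\alpha}(1)$. As $q\to\infty$ with $N/d>1$ fixed,
\[
\varrho\to\frac Nd=\Big(\frac{\sqrt{\kappa_{\rm MP}}+1}{\sqrt{\kappa_{\rm MP}}-1}\Big)^2,
\]
where $\kappa_{\rm MP}$ is the ratio of the two edges of the Marchenko--Pastur law. This is the rate of conjugate gradients. Unlimited local computation only replaces $N/d$ by $(N-m)/(d-m)$.
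\end{remark}

\section{Lower Bounds for the Approximate Newton Step}\label{sec:newton}

We now choose the total sample size just above the dimension:
\begin{equation}\label{eq:gamma}
q\ge2,\qquad N=qm=(1+\gamma)n,\qquad\kappa^{-1/2}\le\gamma\le2\kappa^{-1/2}.
\end{equation}
Such an $m$ exists whenever $q\le n/\sqrt\kappa$. Worst-case bounds for larger $m$ or $q$ follow by adding zero rows.

\begin{theorem}[Rounds]\label{thm:rounds}
There are $c,C>0$ such that the following holds. Assume \eqref{eq:gamma} and $C\le\kappa\le cd$. Consider a $(\kappa,\eps)$-solver with $T$ rounds and a budget of $B\ge d$ bits, and let
\[
\Lambda=\log\min\Big\{\frac1\eps,\frac{d^2}{B\sqrt\kappa}\Big\}.
\]
If $\Lambda\ge C$, then $T\ge c\sqrt\kappa\,\Lambda$.
\end{theorem}

\begin{theorem}[Bits]\label{thm:bits}
There are $c,C>0$ such that the following holds. Assume \eqref{eq:gamma} with $q=2$, and let $C\le\kappa\le d^{2/3}$ and $\eps\le c$. Every $(\kappa,\eps)$-solver, with any number of rounds, has $B\ge c\,d\sqrt\kappa/\log\kappa$.
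\end{theorem}

Chebyshev iteration matches Theorem~\ref{thm:rounds} up to a constant when $\Lambda$ is of order $\log(1/\eps)$. It matches Theorem~\ref{thm:bits} up to logarithmic factors.

\begin{remark}
The hard inputs have i.i.d.\ Gaussian rows and effective dimension $(1-O(\gamma))d$. With two workers, $m$ is thus about half the effective dimension. By contrast, if each of them has $1.5d$ i.i.d.\ Gaussian rows, either local Hessian is a constant-factor preconditioner, and $O(\log(1/\eps))$ rounds suffice for every $\kappa$.
\end{remark}

Both proofs use the following reduction, proved in Appendix~\ref{app:reduction}. It runs the solver for several values of $\lambda$ in parallel, which preserves the factor $\log(1/\eps)$. Put $\tau=640/641$.

\begin{lemma}\label{lem:reduction}
There are constants $c,C,p_0$ such that the following holds. Assume \eqref{eq:gamma} and $C\le\kappa\le cd$, and let $p\ge p_0$ be an integer. Suppose there is a $(\kappa,20^{-p})$-solver with $T$ rounds and $B$ bits. Then in the planted model with $s_0=C(1+\tau^p\gamma d)$, some protocol with $T$ rounds and $Cp^2B$ bits outputs a unit vector with $\Ex\ip{\hat v}v\ge1/2$. This protocol has $J_T=O(d(p+\log\kappa))$.
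\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Take $p=\lfloor\Lambda/3\rfloor$, so that $\eps\le20^{-p}$, and apply Lemma~\ref{lem:reduction}. By \eqref{eq:overlap}, the resulting protocol has $J_T\ge d/10$. Since $m\le N/2\le3n/4$, we have $1+\beta\le4$ and $\varrho\le1+4\gamma$. Hence
\[
\Gamma_T\le4\sum_{t=0}^T(1+4\gamma)^t\le e^{4\gamma(T+1)}/\gamma.
\]
Theorem~\ref{thm:growth} and $B\ge d$ now give
\[
1\le C'e^{4\gamma(T+1)}\Big(\tau^p+\frac{p^2B}{\gamma d^2}\Big)\le C'e^{4\gamma(T+1)}\big(\tau^p+p^2e^{-\Lambda}\big)\le C''e^{4\gamma(T+1)-c'\Lambda}.
\]
For $\Lambda$ above a large constant this yields $T\ge c''\Lambda/\gamma$.
\end{proof}

Theorem~\ref{thm:bits} needs a further argument, since a protocol could use a great many short rounds. Appendix~\ref{app:bits} shows that any $d$ consecutive bits, however interactive, raise a smoothed version of the squared overlap by only $O(\gamma\log\kappa)$.

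\begin{corollary}[Adaptive sketching]\label{cor:sketch}
Suppose a randomized algorithm sees $H\succeq0$ only through $M$ linear measurements $\tr(AH)$, chosen adaptively in $T$ rounds. Each answer may be off by $2^{-b}\kappa\lambda\|A\|_*$, where $b\ge1$ and $\|\cdot\|_*$ is the nuclear norm. If the algorithm has the guarantee of a $(\kappa,\eps)$-solver, then Theorems~\ref{thm:rounds} and~\ref{thm:bits} hold for it with $B=O(Mb+d)$.
\end{corollary}
\begin{proof}
Two workers answer a measurement by posting $\tr(AX_i^\top X_i)/N$. These numbers are at most $\kappa\lambda\|A\|_*$ in absolute value, so $b+O(1)$ bits each suffice.
\end{proof}

In the scheme of \cite{RZP}, a round uses the gradient and about $d/m$ fresh sketches $SHS^\top$ of size $m\times m$. That is about $dm$ measurements. Suppose $m\le d^{0.99}/\kappa$, $b=\mathrm{polylog}(d)$ and $\eps\ge1/\mathrm{poly}(d)$. Then every way of choosing, debiasing and combining that many sketches needs $\Omega(\sqrt\kappa\log(1/\eps))$ rounds.

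\begin{corollary}[Streaming]
Suppose an algorithm makes $P$ passes over a list of at most $2d$ rows, using $S\ge d$ bits of memory. If it has the guarantee of a $(\kappa,\eps)$-solver for a small enough constant $\eps$, then $P\ge c\min\{\sqrt\kappa,\,d/\sqrt S\}$.
\end{corollary}
\begin{proof}
Let $\kappa'=\min\{\kappa,c_1d^2/S\}$ with $c_1$ small. We may assume that $\kappa'$ is large and that $P\le\sqrt{\kappa'}$. Two workers simulate the algorithm in $2P$ rounds with $B=2PS$, so $B\sqrt{\kappa'}\le2c_1d^2$. Apply Theorem~\ref{thm:rounds} with $\kappa'$.
\end{proof}

\begin{remark}
Several questions remain open. Theorem~\ref{thm:rounds} does not cover budgets between $d^2/\sqrt\kappa$ and $d^2$, and its logarithmic factor stops growing at $\log d$. We expect Theorem~\ref{thm:bits} to extend to $\kappa$ of order $d^2$. Finally, our i.i.d.\ instances have $N$ close to $d$. They do not settle the memory conjecture of Sharan, Sidford and Valiant \cite{SSV}, which concerns an unlimited supply of fresh samples.
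\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:reduction}}\label{app:reduction}

Put $\eps=20^{-p}$, $\lambda_0=5/\kappa$, and $\lambda_j=(1+j/p)\lambda_0$ for $1\le j\le p$.

\paragraph{The spectrum.} On $v^\perp$, the stacked data matrix is an $N\times n$ standard Gaussian matrix. Its singular values lie within $\sqrt n+t$ of $\sqrt N$ with probability at least $1-2e^{-t^2/2}$ \cite{DS}. Take $t=(\sqrt N-\sqrt n)/2\ge\gamma\sqrt N/8$. Since $\kappa\le cd$, with probability $0.99$ the eigenvalues of $H$ on $v^\perp$ lie in $[\gamma^2/64,4]\subset[\lambda_0/320,4]$.

Let $a=\ip gv$ and $\zeta=\lambda_0\,g^\top H^+g$. The formula for the mean of an inverse Wishart matrix gives $\Ex\zeta=\lambda_0Nn/(N-n-1)\le20\gamma d$. So with probability $0.98$ we have both $\zeta\le2000\gamma d$ and $a\ge\sqrt{s_0}/2$.

\paragraph{Private noise.} Each worker forms $\tilde X_i=X_i+\eps\sqrt{\lambda_0}\,G_i$, with $G_i$ a private standard Gaussian matrix. From then on it uses only $\tilde X_i$. With $\delta=\eps^2\lambda_0$, the new rows have law $\mathcal N(0,(1+\delta)I-vv^\top)$. Comparing this with $\mathcal N(0,(1+\delta)I)$ gives
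\[
J_T\le\MI(v;g,\tilde X_1,\dots,\tilde X_q)\le\frac{s_0}2+\frac N2\log(1+1/\delta)=O(d(p+\log\kappa)).
\]

With probability $0.99$ the stacked noise matrix has norm at most $3\sqrt N$. The new Hessian then satisfies $\|\tilde H\|\le5\le\kappa\lambda_j$. Also, by the triangle inequality, $\|x\|_{\tilde H+\lambda_jI}$ is within a factor $1\pm3\eps$ of $\|x\|_{H+\lambda_jI}$ for every $x$. So an $\eps$-accurate step for $\tilde H$ is $10\eps$-accurate for $H$.

\paragraph{Parallel solves.} For each $j$, run $O(p)$ independent copies of the solver on $(\tilde H,\lambda_j,g)$, all in the same $T$ rounds. With probability $0.99$, a majority of the copies succeeds for every $j$. Let $\hat u_j$ be the output with the smallest median Euclidean distance to the outputs for that $j$. This selection costs a factor of at most $3$ in the error. Writing $u_j=(H+\lambda_jI)^{-1}g$, we get
\begin{equation}\label{eq:solves}
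\lambda_j\|\hat u_j-u_j\|\le30\eps\sqrt{\lambda_j\,g^\top u_j}\le30\eps\sqrt{a^2+2\zeta}.
\end{equation}

\paragraph{A rational filter.} By partial fractions,
\[
\varphi(h):=\prod_{j=1}^p\frac{\lambda_j}{h+\lambda_j}=\sum_{j=1}^pc_j\frac{\lambda_j}{h+\lambda_j},\qquad c_j=\prod_{i\ne j}\frac{\lambda_i}{\lambda_i-\lambda_j}.
\]
The coefficients satisfy
\[
\sum_j|c_j|\le\sum_j\frac{(2p)^{p-1}}{(j-1)!\,(p-j)!}=\frac{(4p)^{p-1}}{(p-1)!}\le11^p.
\]
We have $\varphi(0)=1$. For $h\ge\lambda_0/320$ we have both $\varphi(h)\le\tau^p$ and $\varphi(h)\le2\lambda_0/h$. Thus $\|\varphi(H)g-av\|^2\le2\tau^p\zeta$.

The server forms $z=\sum_jc_j\lambda_j\hat u_j$. By \eqref{eq:solves},
\[
\|z-av\|\le\sqrt{2\tau^p\zeta}+30(0.55)^p\sqrt{a^2+2\zeta}\le31\sqrt{2\tau^p\zeta}+30(0.55)^pa.
\]
This is at most $a/2$ once $p_0$ and the constant in $s_0$ are large. So $\hat v=z/\|z\|$ has $\ip{\hat v}v\ge\sqrt3/2$ with probability at least $0.9$, and $\Ex\ip{\hat v}v\ge1/2$. \qed

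\section{Proof of Theorem~\ref{thm:bits}}\label{app:bits}

Apply Lemma~\ref{lem:reduction} with $p=p_0$. Read the resulting protocol one bit at a time, and pad it to a length $B'=O(B+d)$ divisible by $d$. It suffices to prove $B'\ge cd/(\gamma\log\kappa)$, so we may assume $B'\le d/\gamma$. Write
\[
Y=Y_1,\qquad E=\ker X_1,\qquad r=\lceil\gamma d\rceil,\qquad\Err=\gamma d\log\kappa.
\]
Recall that $\gamma$ is small, that $\gamma^3\ge1/d$, and that $m$ and $k$ are both $d/2+O(\gamma d)$.

Let $\Pi$ be the public information after a fixed number of bits, and let $J=\MI(v;\Pi)$. Then
\begin{equation}\label{eq:sizes}
J=O(d\log\kappa),\qquad J_0=O(\gamma d),\qquad \MI(Y;\Pi)\le J_0+B'=O(\gamma dr).
\end{equation}
Lemma~\ref{lem:key} gives $\MI(v;\Pi\mid Y_i)\ge J/2-O(\Err)$ for $i=1,2$. Inequality \eqref{eq:conserve} bounds the sum of these two quantities by $J+J_0$. Therefore
\begin{equation}\label{eq:half}
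\MI(v;\Pi\mid Y)=J/2+O(\Err).
\end{equation}
In other words, Lemma~\ref{lem:key} is nearly an equality at all times.

We measure progress with an extra observation, which the protocol does not see. Let $s$ be uniform on $[0,d/100]$ and let $y=sv+W_s$. Here $W$ is a standard Brownian motion, and $s$ and $W$ are independent of everything else. For a law $\pi$ on the sphere, let
\[
\mu_\pi(y)=\frac{\int x\,e^{\ip yx}\,d\pi(x)}{\int e^{\ip yx}\,d\pi(x)}.
\]
This is the posterior mean of $v$ given $(s,y)$ under the prior $\pi$. For an observation $U$, write $\mu[U]=\Ex[v\mid U,s,y]$.

\begin{lemma}\label{lem:kernel}
$\Ex\dist(\mu[\Pi],E+\RR y)^2=O(\Err/d)$.
\end{lemma}
\begin{proof}
Given $(Y,\Pi)$, draw $v_1,\dots,v_r$ independently from the conditional law of $v$. Let $V_j\subset E$ be the span of the first $j$ of them. Take $j$ uniform on $\{0,\dots,r-1\}$. Let $\pi$ be the law of $v$ given $\Pi$, and $\pi'$ its law given $(\Pi,j,v_1,\dots,v_j)$. Put
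\[
D=\Ex\,\KL(\pi'\|\sigma),\qquad L=-\Ex\log\dist(v,V_j).
\]
By exchangeability, $v$ may be replaced by $v_{j+1}$ in both definitions. By the chain rule, $rD$ is then the mean divergence from $\sigma^{\otimes r}$ of the law of $(v_1,\dots,v_r)$ given $\Pi$.

Let $\nu_r$ be the law of $r$ independent uniform unit vectors in a uniformly random $k$-dimensional subspace. Under $\nu_r$, given the first $j\ge1$ vectors, the squared distance of the next one to $V_j$ has law $\mathrm{Beta}(\frac{k-j}2,\frac j2)$. Under $\sigma^{\otimes r}$ it has law $\mathrm{Beta}(\frac{d-j}2,\frac j2)$. In both cases the directions of its components in $V_j$ and $V_j^\perp$ are uniform and independent. So $d\nu_r/d\sigma^{\otimes r}$ is proportional to $\prod_j\dist(v_{j+1},V_j)^{-m}$. The constant of proportionality is at most $1$, because this product is at least $1$.

By data processing from $(Y,v_1,\dots,v_r)$, the mean divergence from $\nu_r$ of the law of $(v_1,\dots,v_r)$ given $\Pi$ is at most $\MI(Y;\Pi)+r\,\MI(v;\Pi\mid Y)$. Hence
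\[
D\le\MI(v;\Pi\mid Y)+\MI(Y;\Pi)/r+mL.
\]
On the other hand, Lemmas~\ref{lem:DV} and~\ref{lem:moment}, applied inside $E$, give
\[
(k-r-1)L\le\MI(v;\Pi\mid Y)+\tfrac r2\log(ed/r).
\]
With \eqref{eq:sizes} and \eqref{eq:half}, these two bounds say that $dL\le J+O(\Err)$ and $D\le J/2+dL/2+O(\Err)$. Also $D-J=\Ex\,\KL(\pi'\|\pi)\ge0$. So both $D$ and $dL$ equal $J+O(\Err)$.

Let $\pi''$ have density proportional to $\dist(\cdot,V_j)^{-(d-r-1)}$ with respect to $\sigma$. Using Lemma~\ref{lem:moment} for its normalizing constant, we obtain
\[
\Ex\,\KL(\pi'\|\pi)=O(\Err),\qquad
\Ex\,\KL(\pi'\|\pi'')\le D-(d-r-1)L+\tfrac r2\log(ed/r)=O(\Err).
\]
Two applications of Lemma~\ref{lem:channel}(a) give $\Ex\|\mu_\pi(y)-\mu_{\pi''}(y)\|^2=O(\Err/d)$. Now $\mu_\pi(y)=\mu[\Pi]$. The law $\pi''$ is invariant under orthogonal maps that fix $V_j$ pointwise, so $\mu_{\pi''}(y)\in V_j+\RR y\subset E+\RR y$.
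\end{proof}

\begin{lemma}\label{lem:block}
Let $\Pi'=(\Pi,M)$, where $M$ consists of the next $d$ bits. Then $\Delta=\mu[\Pi']-\mu[\Pi]$ satisfies $\Ex\|\Delta\|^2=O(\Err/d)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:kernel}, applied to $\Pi$ and to $\Pi'$,
\begin{equation}\label{eq:near}
\Ex\dist(\Delta,E+\RR y)^2=O(\Err/d).
\end{equation}
We will replace $E$ by a subspace of dimension at most $2r$ that the first worker could announce in advance. The principle is that few bits cannot describe many robustly independent vectors near a random subspace, as in \cite{MSSV}.

\emph{Step 1: constructing the subspace.} For fixed $\Pi$, the vector $\Delta$ is a function of $(M,y)$. Set it to zero for values of $M$ that cannot occur. Let $\nu=\nu_\Pi$ be the law of $(\Delta,y)$ when $y=W_s$ and $M$ is an independent uniform word. For a small constant $\delta>0$ and a subspace $Z$, let
\[
\mathcal A(Z)=\{(x,y):\ \dist(x,E+\RR y)<\delta\dist(x,Z+\RR y)\}.
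\]
This set shrinks as $Z$ grows.

Start from $Z_0=\{0\}$. For $i=1,\dots,r$, use fresh randomness to draw a pair $(x_i,y_i)$. Draw it from $\nu$ conditioned on $\mathcal A(Z_{i-1})$ if $\nu(\mathcal A(Z_{i-1}))\ge e^{-4d}$, and from $\nu$ otherwise. Let $Z_i=Z_{i-1}+\RR x_i+\RR y_i$ and $Z=Z_r$. Call the list of pairs $Q$. Given $(E,\Pi)$, its density with respect to $\nu^{\otimes r}$ is at most $e^{4dr}$.

\emph{Step 2: the set $\mathcal A(Z)$ is usually small.} First fix any list of pairs, and let $E$ be uniformly random. We bound the probability that $(x_i,y_i)\in\mathcal A(Z_{i-1})$ for all $i$.

Let $F=Z_{i-1}+\RR y_i$, of dimension $f\le2r$. The $i$th event is empty if $x_i\in F$. Otherwise, let $w$ be the unit vector along $P_{F^\perp}x_i$. The event implies that the projection of $w$ onto $E^\perp\cap F^\perp$ has norm less than $\delta$. The earlier events are unchanged when $E$ is rotated by a map fixing $F$ pointwise. Conditionally on them, the squared norm of this projection therefore has law $\mathrm{Beta}(\frac{m-f}2,\frac k2)$. Since $m-f\ge d/4$, the conditional probability is at most $2^d\delta^{d/4}$. Choose $\delta$ so that this is at most $e^{-5d}$. Then all $r$ events occur with probability at most $e^{-5dr}$.

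Now let $\phi(E,\Pi)$ be the conditional probability that $\nu(\mathcal A(Z))\ge e^{-4d}$. In that case every draw was conditioned, so all $r$ events occur. For each fixed $\Pi$, the average of $\phi$ over uniform $E$ is thus at most $e^{4dr}e^{-5dr}=e^{-dr}$. Since $e^{dr\phi}\le1+e^{dr}\phi$, Lemma~\ref{lem:DV} and \eqref{eq:sizes} give, under the true law,
\[
\Ex\phi\le\frac{\MI(E;\Pi)+\log2}{dr}=O(\gamma).
\]

\emph{Step 3: $\Delta$ is near $Z+\RR y$.} Condition on $v$, both inputs, $\Pi$ and $Q$. Then $M$ is fixed. The density of $(s,y,M)$ with respect to the reference law of Step 1 has second moment at most $2^de^{d/100}\le e^{2d}$. If $\nu(\mathcal A(Z))<e^{-4d}$, Cauchy--Schwarz shows that $(\Delta,y)\in\mathcal A(Z)$ with probability at most $e^{-d}$. Since $\|\Delta\|\le2$, \eqref{eq:near} yields
\begin{equation}\label{eq:nearZ}
\Ex\dist(\Delta,Z+\RR y)^2\le\delta^{-2}O(\Err/d)+4(\Ex\phi+e^{-d})=O(\Err/d).
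\end{equation}

\emph{Step 4: announcing $Q$ changes little.} Let $U$ be $\Pi$ or $\Pi'$. The list $Q$ is generated from $(Y,\Pi)$ and fresh randomness, so $\MI(v;U,Q\mid Y)=\MI(v;U\mid Y)$. The density bound of Step 1 gives $\MI(Y;U,Q\mid v)\le B'+4dr$. By Lemma~\ref{lem:key} and \eqref{eq:half},
\[
\MI(v;U,Q)\le\frac{n\,\MI(v;U\mid Y)+B'+4dr}{n-m}\le\MI(v;U)+O(\Err).
\]
Lemma~\ref{lem:channel}(a) now gives $\Ex\|\mu[U,Q]-\mu[U]\|^2=O(\Err/d)$. Hence $\Delta'=\mu[\Pi',Q]-\mu[\Pi,Q]$ satisfies
\begin{equation}\label{eq:swap}
\Ex\|\Delta-\Delta'\|^2=O(\Err/d).
\end{equation}

\emph{Step 5: little is left to learn inside $Z+\RR y$.} Let $\Sigma=\Cov(v\mid\Pi,Q,s,y)$. The subspace $Z+\RR y$ is determined by $(Q,y)$ and has at most one more dimension than $Z$. Therefore
\[
\Ex\|P_{Z+\RR y}\Delta'\|^2\le\Ex\tr(P_Z\Sigma)+\Ex\|\Sigma\|.
\]
Estimating $P_Zv$ by $0$ or by $P_Zy/s$ bounds the first term by $\Ex\min\{1,2r/s\}=O(\gamma\log\kappa)$. By Lemma~\ref{lem:channel}(b), the second term is at most $(\Ex\tr\Sigma^2)^{1/2}\le10/\sqrt d=O(\gamma)$. Together with \eqref{eq:nearZ} and \eqref{eq:swap}, this proves the lemma.
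\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bits}]
The vectors $\mu[\Pi]$ at the ends of the $B'/d$ blocks form a martingale. By Lemma~\ref{lem:block},
\[
\Ex\|\mu[\Pi_{\rm end}]\|^2-\Ex\|\mu[\Pi_0]\|^2\le C\,\frac{B'}d\,\gamma\log\kappa.
\]
The first term on the left is at least $(\Ex\ip{\hat v}v)^2\ge1/4$. For the second, note that $\MI(v;\Pi_0,s,y)\le s_0/2+d/200$ and $s_0=O(\gamma d)$. Applying \eqref{eq:overlap} to the direction of $\mu[\Pi_0]$ gives $\Ex\|\mu[\Pi_0]\|^2\le1/20$ when $\kappa$ is large. Hence $B'\ge cd/(\gamma\log\kappa)$.
\end{proof}

\section{Auxiliary Technical Results}

\begin{lemma}[Donsker--Varadhan]\label{lem:DV}
For probability laws $P,P'$ and a function $F\ge0$, we have $\Ex_P\log F\le\KL(P\|P')+\log\Ex_{P'}F$.
\end{lemma}

\begin{lemma}\label{lem:moment}
Let $x$ be uniform on the unit sphere of $\RR^D$, and let $V$ be a subspace of dimension $j$. For $0\le p\le D-j-2$,
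\[
\Ex\dist(x,V)^{-p}\le(eD/j)^{j/2},
\]
where the right side is read as $1$ if $j=0$.
\end{lemma}
\begin{proof}
It suffices to treat $j\ge1$ and $p=D-j-2$. The squared distance has law $\mathrm{Beta}(\frac{D-j}2,\frac j2)$, so the expectation equals $\Gamma(\frac D2)/\big(\Gamma(\frac{D-j}2)\Gamma(\frac j2+1)\big)$. Use $\Gamma(\frac D2)\le(D/2)^{j/2}\Gamma(\frac{D-j}2)$ and $\Gamma(t+1)\ge(t/e)^t$.
\end{proof}

\begin{lemma}[Gaussian channel]\label{lem:channel}
Let $\pi,\pi'$ be laws on the unit sphere, let $v\sim\pi'$, and let $y_s=sv+W_s$. Then
\[
\text{(a)}\ \int_0^\infty\Ex\|\mu_{\pi'}(y_s)-\mu_\pi(y_s)\|^2\,ds\le2\,\KL(\pi'\|\pi),
\qquad
\text{(b)}\ \int_0^\infty\Ex\tr\big(\Cov(v\mid y_s)^2\big)\,ds\le1.
\]
\end{lemma}
Part (a) is the mismatched estimation formula \cite{Ve}. It follows from Girsanov's theorem and data processing. Part (b) follows by integrating the stochastic localization identity $\frac d{ds}\Ex\Cov(v\mid y_s)=-\Ex[\Cov(v\mid y_s)^2]$; see \cite{El}.

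\end{document}
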